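\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\defm}[1]{{\it #1}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}
\newtheorem*{known}{Theorem A}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title[The critical wedge angle for regular reflection]{The critical wedge angle for regular reflection in self-similar polytropic potential flow}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the reflection of a plane shock by a wedge in polytropic potential flow. Von Neumann's detachment conjecture asserts that a global regular reflection exists whenever a local one does. Chen and Feldman proved it when the flow behind the incident shock is not supersonic. For stronger shocks they obtained solutions down to an undetermined critical angle, at which the reflected shock might hit the wedge tip.

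We determine this angle: it is the larger of the detachment angle and the maximal steady deflection angle of the flow behind the incident shock. It follows that the conjecture holds for all shock strengths if and only if $\gamma\geq\gamma_*$, where $\gamma_*\approx1.351$ is explicit. In particular it holds for air. When the shock does reach the tip, we find the exact exponential rate at which it approaches. The estimates rest on the ellipticity principle of Elling and Liu.
\end{abstract}

\maketitle

\section{Introduction}

Irrotational isentropic flow of a polytropic gas in the plane is described by a density $\rho$ and a potential $\phi$ with
\begin{alignat*}{1}
\rho_t+\nabla\cdot(\rho\nabla\phi)&=0,\\
\phi_t+\tfrac12|\nabla\phi|^2+h(\rho)&=\text{const}.
\end{alignat*}
Here $\gamma>1$ is fixed, $h(\rho)=(\rho^{\gamma-1}-1)/(\gamma-1)$, and the sound speed $c$ is given by $c^2=\rho^{\gamma-1}$. A \defm{self-similar} flow has the form $\phi=t\psi(\xi)$ with $\xi=(\xi^1,\xi^2)=x/t$. We write
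$$v:=\nabla\psi,\qquad H:=\nabla^2\psi,\qquad \chi:=\psi-\tfrac12|\xi|^2,\qquad z:=\xi-v=-\nabla\chi.$$
Where such a flow is smooth, it satisfies
\begin{alignat}{1}
c^2\tr H-z\cdot Hz&=0,\label{eq:psi}\\
h(\rho)+\chi+\tfrac12|z|^2&=h(\rho_0)\label{eq:bernoulli}
\end{alignat}
with a constant $\rho_0$. Equation \eqref{eq:psi} is elliptic where the \defm{pseudo-Mach number} $L:=|z|/c$ is less than $1$.

In the reflection problem a vertical shock moves to the right into gas at rest with density $\rho_0$, called state (0). At time $0$ it hits the wedge $\{|\xi^2|<\xi^1\tan\theta\}$. By symmetry we consider only $\xi^2>0$, and we treat the \defm{axis} $\{\xi^2=0\}$ as a wall. We choose units in which the gas behind the shock, state (1), has density and sound speed $1$. Then $0<\rho_0<1$, and state (1) is given by
\begin{equation}
v_1=(M,0),\qquad \chi_1=-\tfrac12|\xi|^2+M(\xi^1-\xi_0),\qquad
M^2=2\,\frac{1-\rho_0^{\gamma-1}}{\gamma-1}\,\frac{1-\rho_0}{1+\rho_0}.\label{eq:M}
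\end{equation}
The incident shock is at $\xi^1=\xi_0:=M/(1-\rho_0)$ and meets the wedge in a point $P_0$.

A \defm{local reflection} at a point of the wedge is a straight shock through that point which turns state (1) into a constant state with velocity parallel to the wedge. At $P_0$ the latter is called state (2); we denote its velocity, sound speed and pseudo-potential by $v_2,c_2,\chi_2$. There is a \defm{detachment angle} $\theta_d\in(0,\frac\pi2)$ such that no state (2) exists for $\theta<\theta_d$, whereas for $\theta>\theta_d$ there are two, a weak and a strong one, which depend continuously on $\theta$ (see \cite{cf-book}).

In a global \defm{regular reflection solution}, defined precisely in Section \ref{sec:setting}, the reflected shock starts in $P_0$, bends around an elliptic region, and meets the axis at a \defm{stand-off distance} $d>0$ in front of the tip. Von Neumann's \defm{detachment conjecture} \cite{neumann}, in the formulation of \cite{cf-survey}, says that such a solution exists for every $\theta\in(\theta_d,\frac\pi2)$. His \defm{sonic conjecture} is the same statement for those $\theta$ for which the weak state (2) has $L>1$ in $P_0$.

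Chen and Feldman \cite{cf-annals,cf-book} proved both conjectures for $M\leq1$. However, if $\gamma<3$, then all sufficiently strong shocks have $M>1$; for air this means density ratios above about $3.3$. For $M>1$ their solutions exist down to a \defm{critical angle} $\theta_c\geq\theta_d$, and $\theta_c>\theta_d$ is possible only if the reflected shock runs into the tip. They single out this possibility as the key obstacle to the conjectures \cite{cf-survey,cfx-unique}. Their work does not determine $\theta_c$, nor whether $\theta_c>\theta_d$ ever occurs.

Our main result, Theorem \ref{th:main}, states that a regular reflection solution exists for $\theta\in(\theta_d,\frac\pi2)$ if and only if $\theta>\theta_s$, where $\theta_s$ is the largest angle through which a steady shock can turn state (1). Thus
$$\theta_c=\max\{\theta_d,\theta_s\}.$$
Theorem \ref{th:gamma} compares the two angles. If $\gamma\geq\gamma_*\approx1.351$, for instance if $\gamma=\frac75$ or $\frac53$, then $\theta_s\leq\theta_d$ always, so both conjectures hold for incident shocks of any strength. If $\gamma<\gamma_*$, then sufficiently strong shocks do attach. For that case Theorem \ref{th:standoff} shows that $\sqrt{\theta-\theta_s}\,\log(1/d)$ tends to an explicit positive constant as $\theta\downarrow\theta_s$.

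To keep the shock away from the tip one has to exclude that the flow in a shrinking gap becomes sonic and is turned further than one shock could turn it. We use the idea of Elling and Liu \cite{el-ellipticity}: $L^2$ plus a small barrier cannot have a maximum near $1$. It gives an ellipticity constant near the tip which is independent of $d$. The velocity $v$ is then a uniformly quasiregular map, so its Dirichlet integral is controlled by the area of its image. On the other hand, if $\theta>\theta_s$, each dyadic scale between $d$ and $1$ contributes a fixed amount to that integral.

Several ingredients come from earlier work. The ellipticity principle was extended to shocks in \cite{el-wedge}, and \cite{cf-book} has estimates of this type for regular reflection. Theorem \ref{th:ellipticity} is a local version of them, which we prove in full because we need to know that its constants do not involve $d$. We use the existence theory of \cite{cf-book} and the convexity theorem of \cite{cfx-convex} as stated in Theorem A below. Quasiregularity of gradient maps \cite{bers}, \cite[Chapter 12]{gilbarg-trudinger} and the length--area method \cite{ahlfors} are classical. That attachment should occur at $\theta_s$ is the classical expectation from steady flow \cite{courant-friedrichs}, where the transition was studied by formal hodograph methods \cite{busemann,guderley}. A different nonexistence theorem, for reflections of strong type, is proved in \cite{elling-strong}.

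\section{Regular reflection solutions and the shock polar}
\label{sec:setting}

Let $\tau(\beta):=(\cos\beta,\sin\beta)$ and $n(\beta):=(-\sin\beta,\cos\beta)$, so that the wedge has direction $\tau(\theta)$. Consider a point $\xi$ of a shock which has state (1) on its upstream side. If the unit normal pointing upstream is $n=n(\beta)$, we call $\beta$ the \defm{inclination}. Put
\begin{equation}
s:=(\xi-v_1)\cdot n=M\sin\beta+\xi\cdot n,\label{eq:s}
\end{equation}
and let $k:=z\cdot n$ on the downstream side. The shock conditions say that $\chi$ is continuous and that
$$\rho k=s,\qquad h(\rho)+\tfrac12k^2=\tfrac12s^2,\qquad 0<k<s.$$
These relations are solvable exactly for $s>1$. The solution is unique and has $k<c$. The downstream velocity is
\begin{equation}
v=v_1+W(s)\,n,\qquad W(s):=s-k.\label{eq:jump}
\end{equation}
Differentiation with respect to $s$ gives
\begin{equation}
k'=\frac{k(c^2-s^2)}{s(c^2-k^2)}<\frac ks,\qquad W'=\frac{W(c^2+sk)}{s(c^2-k^2)}>0.\label{eq:Wprime}
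\end{equation}
Hence $\rho=s/k$ and $c$ increase with $s$, and $W$ increases from $0$ to $\infty$.

Fix $\theta\in(\theta_d,\frac\pi2)$ and one of the two states (2). A \defm{regular reflection solution} is a self-similar flow with the following structure.
\begin{enumerate}
\item The reflected shock is a simple $C^1$ arc from $P_0$ to a point $P_2=(-d,0)$ with $d>0$. It touches the walls only in its endpoints and is vertical in $P_2$. Outside the region which it cuts off, the flow consists of states (0) and (1).
\item If $|P_0-v_2|>c_2$, the shock is straight from $P_0$ to the first point $P_1$ on the circle $|\xi-v_2|=c_2$. In this case $\Sigma$ is the closed arc of that circle from $P_1$ to $v_2+c_2\tau(\theta)$, and $\chi=\chi_2$ between $\Sigma$ and $P_0$. Otherwise $P_1:=P_0$ and $\Sigma:=\{P_0\}$.
\item The rest is a Jordan domain $\Omega$, bounded by $\Sigma$, by the open $C^2$ shock arc $S$ from $P_1$ to $P_2$, and by two wall segments which meet in the tip $0$.
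\item $\chi\in C^1(\overline\Omega)\cap C^3(\overline\Omega\setminus(\Sigma\cup\{0,P_2\}))$ solves \eqref{eq:psi}, \eqref{eq:bernoulli} with $L<1$ in $\overline\Omega\setminus\Sigma$. On $\Sigma$ we have $\chi=\chi_2$ and $v=v_2$, on the walls $v$ is tangential, and on $S$ the shock conditions hold.
\end{enumerate}
The solution is \defm{admissible} \cite[Definition 3.1]{cfx-unique} if state (2) is the weak one, if
\begin{equation}
\chi_2\leq\chi\leq\chi_1\qquad\text{in }\Omega,\label{eq:order}
\end{equation}
and if on $S$ the function $\chi_1-\chi$ has nonpositive derivatives in the direction $(0,1)$ and in the direction in which the reflected shock leaves $P_0$. We use the last condition only through the following known results.

\begin{known}
\begin{enumerate}
\item[(a)] If $M\leq1$, there is an admissible solution for every $\theta\in(\theta_d,\frac\pi2)$.
\item[(b)] If $M>1$, there is $\theta_c\in[\theta_d,\frac\pi2)$ such that an admissible solution exists for every $\theta\in(\theta_c,\frac\pi2)$. If $\theta_c>\theta_d$, there is a sequence of admissible solutions with $\theta\to\theta_c$ and $d\to0$. Its limit is a weak solution for $\theta=\theta_c$ whose reflected shock is attached to the tip.
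\item[(c)] For every admissible solution, $\Omega$ is convex.
\end{enumerate}
\end{known}

Parts (a) and (b) are due to Chen and Feldman \cite[Chapters 2, 10, 15--17]{cf-book}; see \cite[Section 3]{cfx-unique} for a summary. Part (c) is due to Chen, Feldman and Xiang \cite{cfx-convex}.

For $M>1$, the \defm{steady shock polar} consists of the velocities behind shocks through the origin:
$$\Pi(\beta):=v_1+W(M\sin\beta)\,n(\beta),\qquad \arcsin\tfrac1M\leq\beta\leq\tfrac\pi2.$$
Write $\Pi=q\,\tau(\Theta)$ with $q>0$. The deflection $\Theta(\beta)$ vanishes in both endpoints, and $0<\Theta<\beta$ in between. We define
$$\theta_s:=\max\Theta\quad\text{if }M>1,\qquad\theta_s:=0\quad\text{if }M\leq1.$$
The next lemma is well known (see e.g.\ \cite{cf-book}); we include a short proof.

\begin{lemma}
\label{lem:polar}%
Let $M>1$. Then $\Theta$ has exactly one interior critical point $\beta_*$. There $\Theta''<0$ and $q<c$.
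\end{lemma}
\begin{proof}
We have $\Pi=M\cos\beta\,\tau(\beta)-k\,n(\beta)$ and $s=M\sin\beta$. Therefore $\Theta=\beta-\arctan(k/(M\cos\beta))$, and by \eqref{eq:Wprime}
$$\Theta'=\frac{W'}{q^2}\big(M^2-s^2-E(s)\big),\qquad E:=\frac{kW}{W'}=\frac{p(c^2-k^2)}{c^2+p},\qquad p:=sk.$$
The last expression for $E$ increases with $c$. From \eqref{eq:Wprime} we get $c'>0$, $k'<k/s$ and $p'>-sp/(c^2-k^2)$. Hence
$$E'>-\frac{s\,c^2p}{(c^2+p)^2}-\frac{2k^3}{c^2+p}>-\frac s4-s.$$
So $s^2+E(s)$ has positive derivative, which gives uniqueness of $\beta_*$ and $\Theta''(\beta_*)<0$. In $\beta_*$ we have $q^2-k^2=M^2-s^2=E<c^2-k^2$.
\end{proof}

Let $v_*:=\Pi(\beta_*)$, and let $q_*$ and $c_*$ be the speed and sound speed there. By the lemma, the polar touches the line $\R\tau(\theta_s)$ only in $v_*$, its curvature $K$ in $v_*$ is positive, and
$$\mu:=\sqrt{1-q_*^2/c_*^2}\in(0,1).$$

\section{The ellipticity principle near the wedge tip}

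Let $B_r$ be the open disk of radius $r$ centered in the tip.

\begin{theorem}[Ellipticity near the tip]
\label{th:ellipticity}%
Let $M>1$ and let $I\subset(\theta_d,\frac\pi2)$ be compact. There are $r_0,\lambda,\hat c>0$, depending only on $\gamma,\rho_0,I$, such that every admissible solution with $\theta\in I$ satisfies
$$L^2\leq1-\lambda\quad\text{and}\quad1\leq c\leq\hat c\quad\text{in }\Omega\cap B_{r_0},\qquad s\geq1+\lambda\quad\text{on }S\cap B_{r_0}.$$
\end{theorem}
\begin{proof}
The set $\Sigma$ is determined by state (2), varies continuously with $\theta$, and does not contain $0$. So we can choose $r_0\leq(M-1)/4$ such that $X:=\overline\Omega\cap\overline B_{2r_0}$ misses $\Sigma$ for all $\theta\in I$. By \eqref{eq:bernoulli} and $\chi\geq\chi_2$ we have $c\leq\hat c$ in $X$. By $L\leq1$ and $\chi\leq\chi_1$,
$$h(\rho)+\tfrac12c^2\geq h(\rho_0)-\chi_1=\tfrac12|\xi-v_1|^2\geq\tfrac18(M+1)^2>\tfrac12\qquad\text{in }X.$$
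Thus $\rho-1$ has a positive lower bound in $X$. On $\overline S\cap X$ it follows that $s$ stays in a fixed compact subset of $(1,\infty)$, so that $k$, $W$, $W'$ and $c^2-k^2$ lie between positive constants.

From \eqref{eq:bernoulli} we get $\nabla(c^2)=(\gamma-1)Hz$, hence
\begin{equation}
c^2\nabla(L^2)=2z-mHz,\qquad m:=2+(\gamma-1)L^2.\label{eq:gradL}
\end{equation}
We claim that $L^2-\epsilon|\xi|^2\leq1-4\epsilon r_0^2$ in $X$ for a small $\epsilon>0$ which depends only on $\gamma,\rho_0,I$. This gives $L^2\leq1-3\epsilon r_0^2$ in $\Omega\cap B_{r_0}$, as required.

Suppose the claim fails, and consider a maximum point of $L^2-\epsilon|\xi|^2$ in $X$. There $|\xi|<2r_0$ and $0\leq1-L^2=O(\epsilon)$. The point is not the tip, where the two slip conditions force $z=0$. In the remaining cases, subscripts denote directional derivatives and components of $H$.

\emph{Interior points.} This is the argument of \cite{el-ellipticity}. Let $e:=z/|z|$ and let $f\perp e$ be a unit vector. Since $\nabla(L^2)=O(\epsilon)$, \eqref{eq:gradL} gives $He=\frac2me+O(\epsilon)$. By \eqref{eq:psi}, $H_{ff}=-(1-L^2)H_{ee}$, so $Hf=O(\epsilon)$. Differentiating \eqref{eq:gradL},
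\begin{alignat*}{1}
2\epsilon c^2\geq c^2(L^2)_{ff}&=2-m|z|\psi_{eff}+O(\epsilon),\\
2\epsilon c^2\geq c^2(L^2)_{ee}&=-m|z|\psi_{eee}+O(1).
\end{alignat*}
Now write \eqref{eq:psi} as $\tr H=L^2\,e\cdot He$ and differentiate in the direction $e$. The derivative of the unit field $z/|z|$ is a bounded multiple of $f$, so
$$\psi_{eff}=-(1-L^2)\psi_{eee}+O(\epsilon).$$
By the second inequality, the right side is at most $O(\epsilon)$. This contradicts the first inequality.

\emph{Points on the open wall segments.} Even reflection across a straight wall gives a $C^3$ solution \cite[proof of Theorem 2]{el-ellipticity}. Both walls lie on lines through $0$, so $|\xi|^2$ is even too, and the previous case applies.

\emph{Points on the shock.} Write $z=kn+u\tau$. Then $u^2=c^2-k^2+O(\epsilon)$ is bounded away from $0$. This excludes $P_2$, where $u=0$. On $S$ define the curvature $\kappa$ by $n_\tau=\kappa\tau$. Then $s_\tau=\kappa u$, and differentiating \eqref{eq:jump} along $S$ gives
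$$H_{\tau\tau}=\kappa W,\qquad H_{n\tau}=\kappa uW'.$$
By \eqref{eq:gradL}, the first-order condition along $S$ is $u\big(2-m\kappa(W+kW')\big)=O(\epsilon)$. Hence
$$m\kappa(W+kW')=2+O(\epsilon),$$
and $\kappa$ lies between positive constants. Equation \eqref{eq:psi} reads
$$(c^2-k^2)H_{nn}=2kuH_{n\tau}-(c^2-u^2)H_{\tau\tau},$$
so $H_{nn}=\kappa(2kW'-k^2W/u^2)+O(\epsilon)$. Substituting into \eqref{eq:gradL} and using \eqref{eq:Wprime},
\begin{alignat*}{1}
c^2(L^2)_n&=2k-m(uH_{n\tau}+kH_{nn})\\
&=\frac{m\kappa c^2}{u^2}\big(kW-(c^2-k^2)W'\big)+O(\epsilon)
=-\frac{m\kappa c^4W}{su^2}+O(\epsilon).
\end{alignat*}
But $n$ is the outer normal of $\Omega$, so $(L^2)_n\geq2\epsilon\,\xi\cdot n$ in a maximum point. For small $\epsilon$ this is a contradiction.
\end{proof}

\section{The velocity map}

In $\Omega$, equation \eqref{eq:psi} can be written as $\tr(AH)=0$ with
$$A:=\frac{\mathrm{Id}-c^{-2}z\otimes z}{\sqrt{1-L^2}}>0,\qquad\det A=1.$$
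Let $J:=-\det H$. By the Cayley--Hamilton theorem $(AH)^2=J\,\mathrm{Id}$. This gives the identity below, and the inequality follows by taking its trace:
\begin{equation}
HAH=JA^{-1},\qquad|H|^2\leq\frac{2J}{1-L^2}.\label{eq:qr}
\end{equation}
In particular $J\geq0$. Hence the degree of $v:\overline\Omega\to\R^2$ at any point outside $v(\partial\Omega)$ is nonpositive. This degree is the winding number of $v|_{\partial\Omega}$, where $\partial\Omega$ is traversed counterclockwise.

In the velocity plane we use polar coordinates $v_1+\ell\,n(\beta)$. The line $\R\tau(\theta)$ is given by
$$\ell=R(\beta):=\frac{M\sin\theta}{\cos(\beta-\theta)},\qquad|\beta-\theta|<\frac\pi2.$$
Let $\sigma(\beta):=\max_{\overline\Omega}\xi\cdot n(\beta)\geq0$ be the support function of $\Omega$. If the maximum is attained on $S$, then the shock has inclination $\beta$ there, and by \eqref{eq:s}, \eqref{eq:jump} the velocity behind it has
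$$\ell=w(\beta):=W\big(M\sin\beta+\sigma(\beta)\big).$$

\begin{theorem}
\label{th:support}%
For every regular reflection solution and all $\beta\in(\theta,\frac\pi2)$,
$$\sigma(\beta)>d\sin\beta\qquad\text{and}\qquad w(\beta)\leq R(\beta).$$
\end{theorem}
\begin{remark}
Neither admissibility nor convexity is assumed here, and state (2) may be the strong one.
\end{remark}
\begin{proof}
Maximize $\xi\cdot n(\beta)$ over the whole closed region behind the reflected shock. On the wedge this function is $\leq0$. On the axis segment it is largest in $P_2$, where it equals $d\sin\beta$, and it increases from $P_2$ along the shock. So every maximum point is a shock point with normal $n(\beta)$. If the closed straight part of the shock has this normal, then $\xi\cdot n(\beta)=P_0\cdot n(\beta)<0$ on it. Hence all maximum points lie on $S$. This proves the first inequality and shows that $w(\beta)$ is defined.

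Suppose that $w>R$ somewhere, hence on an interval. The maximum point is unique for all but countably many $\beta$. By Sard's theorem, almost every $\beta$ is a regular value of the inclination of $S$. Choose $\beta$ in the interval with both properties, and let $Q$ be the maximum point. The curvature in $Q$ is nonzero, hence positive. The other points of $\overline S$ with normal $n(\beta)$ therefore form a compact set, on which $\xi\cdot n(\beta)<\sigma(\beta)$.

The ray $\{v_1+\ell\,n(\beta):\ell>0\}$ misses the image of the axis segment. It can meet the images of the wedge segment and of $\Sigma$ only at $\ell=R(\beta)$. So for small $\epsilon>0$ the curve $v|_{\partial\Omega}$ meets the part $\ell\geq w(\beta)-\epsilon$ of the ray only once, namely when $\xi=Q$. There the normal, which is the direction of $v-v_1$, turns counterclockwise. Thus the winding number about $v_1+(w(\beta)-\epsilon)n(\beta)$ is $+1$, which is impossible.
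\end{proof}

\begin{corollary}
\label{cor:nonexistence}%
There is no regular reflection solution with $\theta\leq\theta_s$.
\end{corollary}
\begin{proof}
If $\theta\leq\theta_s$, there is $\beta\in(\theta,\frac\pi2)$ with $\Theta(\beta)=\theta$, that is, $W(M\sin\beta)=R(\beta)$. Since $\sigma(\beta)>0$ and $W'>0$, we would have $w(\beta)>R(\beta)$.
\end{proof}

For admissible solutions we can identify the image of $v$.

\begin{lemma}
\label{lem:area}%
Consider an admissible solution, and let $\beta_2$ be the inclination in $P_1$. Then $\theta-\frac\pi2<\beta_2\leq\theta$. The set
$$D:=\{v_1+\ell\,n(\beta):\ \beta_2<\beta<\tfrac\pi2,\ w(\beta)<\ell<R(\beta)\}$$
lies in the triangle with vertices $0,v_1,v_2$. Moreover $v(\overline\Omega)\subset\overline D$, and for every Borel function $g\geq0$
\begin{equation}
\int_\Omega g(v)\,J\,d\xi=\int_Dg(v)\,dv.\label{eq:area}
\end{equation}
\end{lemma}
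\begin{proof}
As $\Omega$ is convex, the inclination decreases along $S$ from $\frac\pi2$ in $P_2$ to $\beta_2\geq\theta-\pi$ in $P_1$, and $v=v_1+w(\beta)n(\beta)$ on $\overline S$. The condition $v_2\cdot n(\theta)=0$ reads $w(\beta_2)\cos(\beta_2-\theta)=M\sin\theta$, so $\beta_2>\theta-\frac\pi2$. The tangent in $P_1$ supports $\Omega$ and contains $P_0$, so $P_0\cdot n(\beta_2)\geq0$, that is, $\beta_2\leq\theta$.

The curve $\ell=R(\beta)$, $\beta_2\leq\beta\leq\frac\pi2$, is the segment between $v_2$ and $0$, so $D$ lies in the triangle. The curve $v|_{\partial\Omega}$ runs from $0$ to $v_2$ within the line $\R\tau(\theta)$. It then follows $\ell=w(\beta)$ with $\beta$ increasing from $\beta_2$ to $\frac\pi2$, and returns to $0$ within the axis. Up to a null set, its winding number is therefore $-1$ on $D$, $+1$ on $\{\beta_2<\beta<\frac\pi2,\ R<\ell<w\}$, and $0$ elsewhere. The second set must be empty. Since $J\geq0$, almost every point of $D$ has exactly one preimage, and almost every other point has none. The area formula gives \eqref{eq:area}.

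On the open set $\Omega\cap v^{-1}(\R^2\setminus\overline D)$ we have $J=0$ by \eqref{eq:area}, hence $H=0$ by \eqref{eq:qr}. So $v$ is constant on each component, and each component is both open and closed in $\Omega$. As $v(0)\neq v_2$, the set is empty.
\end{proof}

\section{The critical wedge angle}
\label{sec:main}

\begin{theorem}[Critical wedge angle]
\label{th:main}%
Let $\gamma>1$, $0<\rho_0<1$ and $\theta\in(\theta_d,\frac\pi2)$. The following are equivalent:
\begin{enumerate}
\item[(a)] there is an admissible solution;
\item[(b)] there is a regular reflection solution;
\item[(c)] $\theta>\theta_s$.
\end{enumerate}
In particular $\theta_c=\max\{\theta_d,\theta_s\}$ for $M>1$.
\end{theorem}
\begin{proof}
Clearly (a) implies (b), and (b) implies (c) by Corollary \ref{cor:nonexistence}. For $M\leq1$ the rest is Theorem A(a), so let $M>1$. By Theorem A(b) it suffices to bound $d$ from below for admissible solutions whose angles lie in a compact subset of $(\max\{\theta_d,\theta_s\},\frac\pi2)$.

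We begin with an arbitrary compact $I\subset(\theta_d,\frac\pi2)$ and an admissible solution with $\theta\in I$. Constants depend only on $\gamma,\rho_0,I$. Introduce coordinates $(x,y)$ and $(r,\alpha)$ by
\begin{equation}
x=\xi\cdot\tau(\theta),\quad y=\xi\cdot n(\theta),\qquad(x,\mu y)=r(\cos\alpha,\sin\alpha).\label{eq:coords}
\end{equation}
The factor $\mu$ will matter only in Section \ref{sec:standoff}. Note that $r\leq|\xi|\leq r/\mu$.

For $d<r<\mu r_0$, let $\Gamma_r$ be the arc of the level curve of $r$ which starts on the wedge and runs through $\Omega$ until it first meets $\partial\Omega$ again. On this arc $d<|\xi|<r_0$, so its endpoint $Q_r$ lies on $S$. By the Cauchy--Schwarz inequality,
$$\big(\diam v(\Gamma_r)\big)^2\leq\frac{\pi r^2}{\mu^2}\int_{\Gamma_r}|H|^2\,d\alpha.$$
We integrate and apply \eqref{eq:qr}, Theorem \ref{th:ellipticity} and Lemma \ref{lem:area}:
\begin{equation}
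\int_{\{d<r<\mu r_0\}}\big(\diam v(\Gamma_r)\big)^2\,\frac{dr}r
\leq\frac\pi\mu\int_{\Omega\cap B_{r_0}}|H|^2\,d\xi
\leq\frac{2\pi}{\mu\lambda}|D|\leq C.\label{eq:length-area}
\end{equation}

Let $\beta$ be the inclination in $Q_r$. There $s\geq1+\lambda$ and $|s-M\sin\beta|\leq r/\mu$. Put $r_1:=\mu\min\{r_0,\lambda/2\}$. For $d<r<r_1$ we get $M\sin\beta\geq1+\lambda/2$, and \eqref{eq:jump} yields
\begin{equation}
|v(Q_r)-\Pi(\beta)|\leq Cr.\label{eq:near-polar}
\end{equation}

Now assume also that $\min I>\theta_s$. Then the distance from the polar to the line $\R\tau(\theta)$ is at least some $2\epsilon>0$ for all $\theta\in I$. In the initial point of $\Gamma_r$ the velocity lies on that line. By \eqref{eq:near-polar} there is a constant $r_2\in(0,r_1)$ such that $\diam v(\Gamma_r)\geq\epsilon$ for $d<r<r_2$. So \eqref{eq:length-area} gives $\epsilon^2\log(r_2/d)\leq C$, which is the desired bound.
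\end{proof}

\section{Dependence on the adiabatic exponent}

It remains to decide which of $\theta_d$ and $\theta_s$ is larger. Define
\begin{equation}
\gamma_*:=1+\max_{Z>2}\ \frac{\log(2-2Z^{-2})}{\log\frac{Z(Z-1)}{Z-2}}.\label{eq:gammastar}
\end{equation}
Numerically $\gamma_*\approx1.351$. We need only
$$\tfrac43<\gamma_*<\tfrac75.$$
For the lower bound take $Z=4$ and note that $(15/8)^3>6$. The upper bound holds because $Z(Z-1)/(Z-2)\geq3+2\sqrt2$ and $(3+2\sqrt2)^2>2^5$.

\begin{theorem}
\label{th:gamma}%
\begin{enumerate}
\item[(a)] If $M>1$, then $\rho_0<\frac12$, and $\theta_s>\theta_d$ if and only if $\tan^2\theta_s>1-2\rho_0$.
\item[(b)] If $\gamma\geq\gamma_*$, then $\theta_s\leq\theta_d$ for all $\rho_0\in(0,1)$.
\item[(c)] If $1<\gamma<\gamma_*$, then $\theta_s>\theta_d$ for all sufficiently small $\rho_0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\nu:=\gamma-1$. The quotient $(1-\rho_0^\nu)/\nu$ decreases in $\nu$ and is less than $\log(1/\rho_0)$.

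(a) If $\rho_0\geq\frac12$, then \eqref{eq:M} gives $M^2\leq\frac23\log2<1$. So we may define $\theta_\sharp\in(0,\frac\pi4)$ by $\tan^2\theta_\sharp=1-2\rho_0$.

Let $P$ be a point of the wedge. The vector $P-v_1$ has normal component $V=M\sin\theta$; let $a$ be the modulus of its tangential component. Consider a shock through $P$ whose normal makes the angle $\vartheta$ with $n(\theta)$, counted towards that tangential component. It has $s=V\cos\vartheta+a\sin\vartheta$, and it is a local reflection if and only if $W(s)\cos\vartheta=V$. As $s>W(s)$, this forces $0<\vartheta<\frac\pi2$. So the local reflections at $P$ correspond to the solutions $\vartheta\in(0,\frac\pi2)$ of
\begin{equation}
a=\frac{W^{-1}(V/\cos\vartheta)-V\cos\vartheta}{\sin\vartheta}.\label{eq:local}
\end{equation}
The right side tends to $\infty$ in both endpoints. At the tip and at $P_0$ the values of $a$ are, respectively,
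$$a'=M\cos\theta,\qquad a''=\frac{M}{(1-\rho_0)\cos\theta}-M\cos\theta.$$
The difference $a''-a'$ has the sign of $\theta-\theta_\sharp$. The local reflections at the tip are the steady shocks with deflection $\theta$.

If $\theta_s>\theta_\sharp$, then for $\theta=\theta_\sharp$ there is a local reflection at the tip, hence also at $P_0$. So $\theta_d\leq\theta_\sharp<\theta_s$. Conversely, suppose that $\theta_d<\theta_s\leq\theta_\sharp$, and take $\theta=\theta_s$. Then \eqref{eq:local} has two solutions for $a=a''$, hence at least two for $a=a'\geq a''$. This contradicts Lemma \ref{lem:polar}.

For (b) and (c) we parametrize the steady shocks with deflection $\theta_\sharp$. They are the solutions, with $\theta_\sharp<\beta<\frac\pi2$, of
$$\tan\beta=\rho\tan(\beta-\theta_\sharp),\qquad q\cos(\beta-\theta_\sharp)=M\cos\beta,\qquad2h(\rho)=M^2-q^2.$$
Set $1+\tan\theta_\sharp\tan\beta=(1-\rho_0)Z$, so that $Z$ ranges over $(2,\infty)$. The system becomes
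\begin{equation}
\rho=\frac{Z((1-\rho_0)Z-1)}{Z-2},\qquad
\rho^\nu-1=B\Big(1-\frac{2}{(1-\rho_0)Z^2}\Big),\label{eq:Z}
\end{equation}
where $B:=(1-\rho_0^\nu)(1-\rho_0)/(1+\rho_0)$.

(b) We may assume $M>1$. Then $\rho_0<\frac13$, since otherwise $\nu>\frac13$ gives $M^2\leq3(1-3^{-1/3})<1$. By (a) it suffices to show that \eqref{eq:Z} has no solution. A solution would satisfy
\begin{equation}
\rho^\nu-1\leq Bb,\qquad b:=1-2Z^{-2}\in(\tfrac12,1).\label{eq:Zineq}
\end{equation}
For fixed $\rho>1$ and $\rho_0$, the quotient $(\rho^\nu-1)/(1-\rho_0^\nu)$ increases with $\nu$. So \eqref{eq:Zineq} remains true if we lower $\nu$ to $\gamma_*-1<\frac25$, which we now do.

Let $\frac15\leq\rho_0<\frac13$. Then
$$\frac1{\sqrt3}<\tan\theta_\sharp=\frac{(\rho-1)\tan\beta}{\rho+\tan^2\beta}\leq\frac{\rho-1}{2\sqrt\rho},$$
so $\rho>3$. Hence $\rho^\nu-1>\nu\log3>\frac23\nu\log5\geq B$, contrary to \eqref{eq:Zineq}.

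Let $\rho_0<\frac15$. By concavity and $(3/5)^{2/5}>4/5$ we have $(1-2\rho_0)^\nu\geq1-\rho_0$. Moreover $\rho\geq(1-2\rho_0)Z(Z-1)/(Z-2)$. With \eqref{eq:gammastar} we obtain
$$\rho^\nu-1\geq(1-\rho_0)(1+b)-1>(1-3\rho_0)b.$$
On the other hand $\rho_0^\nu>\sqrt{\rho_0}>2\rho_0$, so
$$B<(1-2\rho_0)\frac{1-\rho_0}{1+\rho_0}<1-3\rho_0.$$
Again this contradicts \eqref{eq:Zineq}.

(c) As $\rho_0\to0$ we have $B\to1$ and $M^2\to2/\nu>1$. Let $Z$ be a maximum point in \eqref{eq:gammastar}. For small $\rho_0$, the left side of the second equation in \eqref{eq:Z} is smaller than the right side at this $Z$. The left side tends to $\infty$ as $Z\to2$ and as $Z\to\infty$. So there are two steady shocks with deflection $\theta_\sharp$. By Lemma \ref{lem:polar} we have $\theta_s>\theta_\sharp$, and (a) applies.
\end{proof}

Combining Theorems \ref{th:main} and \ref{th:gamma} with Theorem A(b) we obtain:

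\begin{corollary}[Detachment conjecture]
If $\gamma\geq\gamma_*$, in particular if $\gamma\geq\frac75$, then an admissible solution exists for every incident shock and every $\theta\in(\theta_d,\frac\pi2)$.

If $1<\gamma<\gamma_*$, in particular if $\gamma\leq\frac43$, and if the incident shock is sufficiently strong, then no regular reflection solution exists for $\theta$ in the nonempty interval $(\theta_d,\theta_s]$. For $\theta=\theta_s$ there is a weak solution whose reflected shock is attached to the tip.
\end{corollary}

\begin{remark}
The nonexistence statement concerns the conjectured pattern, which has $d>0$. For $\theta_d<\theta<\theta_s$ one expects a solution with an attached shock, in which the tip acts as a second reflection point. Problems with two reflection points are solved, for a restricted range of parameters, in \cite{cchlw}. We do not construct such solutions here.
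\end{remark}

\section{The stand-off distance near attachment}
\label{sec:standoff}

Recall $\beta_*,v_*,q_*,K,\mu$ from Section \ref{sec:setting}, and let
$$\omega:=\arctan\big(\mu\tan(\beta_*-\theta_s)\big)\in(0,\tfrac\pi2).$$

\begin{theorem}[Stand-off distance]
\label{th:standoff}%
Suppose that $\theta_s>\theta_d$. Then the stand-off distances of admissible solutions satisfy
$$\lim_{\theta\downarrow\theta_s}\sqrt{\theta-\theta_s}\;\log\frac1d=\pi\mu\omega\sqrt{\frac{2}{q_*K}}.$$
\end{theorem}
\begin{remark}
Between the scales $d$ and $1$ the domain $\Omega$ is nearly a sector, and $v$ maps it onto the narrow neck between the polar and the line $\R\tau(\theta)$. The proof compares the conformal moduli of the sector and the neck.
\end{remark}
\begin{proof}
Put $\delta:=\theta-\theta_s$ and $T:=\log(1/d)$. We use the notation of Section \ref{sec:main}, with $I$ a compact interval whose left endpoint is $\theta_s$. Fix a small $\eta>0$; throughout, $\delta$ is sufficiently small in terms of $\eta$. Constants $C$ and those in the $O$ notation depend only on $\gamma,\rho_0$, while $C_\eta$ may depend on $\eta$ too.

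\emph{Step 1: the support function.} For $\beta$ near $\beta_*$, Theorem \ref{th:support} gives
$$W\big(M\sin\beta+\sigma(\beta)\big)\leq R(\beta)=W(M\sin\beta)+\frac{q\sin(\theta-\Theta(\beta))}{\cos(\beta-\theta)}.$$
Hence $d\sin\beta\leq\sigma(\beta)\leq C(\delta+(\beta-\beta_*)^2)$. In particular $d\leq C\delta$. Let $\xi\in S$ have inclination $\beta=\beta_*+O(\delta^{1/4})$. Then $0\leq\xi\cdot n(\beta)\leq C\delta^{1/2}$ and $\xi\cdot n(\beta\pm\delta^{1/4})\leq C\delta^{1/2}$, so $|\xi|\leq C\delta^{1/4}$. Since $n(\beta)$ is the direction of $v-v_1$, we have shown that
\begin{equation}
\xi\in S,\quad v(\xi)=v_*+O(\delta^{1/4})\qquad\Longrightarrow\qquad\xi=O(\delta^{1/4}).\label{eq:localize}
\end{equation}

\emph{Step 2: the neck.} In the velocity plane use the coordinates $U:=v\cdot\tau(\theta)$ and $N:=-v\cdot n(\theta)$. Near $v_*$ the polar is a graph $N=N_\Pi(U)$ which depends smoothly on $\delta$. By Taylor expansion, for $|U-q_*|<3\eta$,
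\begin{equation}
N_\Pi(U)=(1+O(\eta))N_0(U),\qquad N_0(U):=q_*\delta+\tfrac12K(U-q_*)^2.\label{eq:N0}
\end{equation}
We claim that
\begin{equation}
0\leq N\leq N_\Pi(U)\qquad\text{on }\overline D\cap\{|U-q_*|<3\eta\}.\label{eq:neck}
\end{equation}
Indeed, a point $v_1+\ell\,n(\beta)$ of $D$ has
$$U=M\cos\theta-\ell\sin(\beta-\theta),\qquad N=M\sin\theta-\ell\cos(\beta-\theta)>0.$$
Let $\Pi(\beta')$ be the point of the graph with the same $U$; note that $\beta'>\theta$. If $N>N_\Pi(U)$, these formulas give $\beta>\beta'$ and $\ell<W(M\sin\beta')<w(\beta)$, which is impossible in $D$. This proves \eqref{eq:neck}. Set
$$\Lambda:=\int_\R\frac{dU}{N_0(U)}=\pi\sqrt{\frac{2}{q_*K\delta}}.$$
We have to show that $T/\Lambda\to\mu\omega$.

\emph{Step 3: transformation of the energy.} Let
$$\Omega_\eta:=\{\xi\in\Omega:\ r<\eta,\ |v-v_*|\leq\eta\}.$$
On the convex set $\Omega\cap B_{r_0}$ we have $|\nabla\chi|\leq\hat c$, and $\chi=\chi_1$ in $P_2$. So \eqref{eq:bernoulli} gives $h(\rho)+\frac12q_*^2=\frac12M^2+O(\eta)$ on $\Omega_\eta$, that is, $c=c_*+O(\eta)$. Hence $A=\operatorname{diag}(\mu,\mu^{-1})+O(\eta)$ on $\Omega_\eta$ in the coordinates $(x,y)$. Define
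$$\mathcal E(F;X):=\int_X\big(\mu F_x^2+\mu^{-1}F_y^2\big)\,dx\,dy=\int_X\big(F_r^2+r^{-2}F_\alpha^2\big)\,r\,dr\,d\alpha.$$
Let $G$ be a Lipschitz function of the velocity. By \eqref{eq:qr} we have
$$\nabla(G\circ v)\cdot A\nabla(G\circ v)=J\,\nabla G\cdot A^{-1}\nabla G$$
almost everywhere, both sides being $0$ where $J=0$. So \eqref{eq:area} yields
\begin{equation}
\mathcal E(G\circ v;\Omega_\eta)\leq(1+C\eta)\int_{D\cap\{|v-v_*|\leq\eta\}}\big(\mu^{-1}G_U^2+\mu G_N^2\big)\,dU\,dN.\label{eq:energy}
\end{equation}

\emph{Step 4: the sector.} Call $r\in(d,\eta)$ \defm{good} if $|v-v_*|\leq\eta$ on $\Gamma_r$. The polar meets $\R\tau(\theta_s)$ only in $v_*$. By \eqref{eq:near-polar} and compactness, there is $\eta'>0$, depending on $\eta$, such that $r$ is good whenever $\delta$, $r$ and $\diam v(\Gamma_r)$ are all less than $\eta'$. Then \eqref{eq:length-area} implies
\begin{equation}
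\int_{\{r\in(d,\eta)\text{ not good}\}}\frac{dr}r\leq C_\eta.\label{eq:bad}
\end{equation}
As $d\leq C\delta$, there are good radii $r_-\leq C_\eta d$ and $r_+\geq1/C_\eta$. In $Q_{r_\pm}$ the inclination is $\beta_*+O(\eta)$, so in the $(x,\mu y)$ plane the tangents there make an angle $\omega+O(\eta)$ with the wedge. The convex set $\Omega$ lies below the tangent in $Q_{r_-}$. Therefore
\begin{equation}
\alpha\leq\omega+C\eta\qquad\text{on }\Omega\cap\{r\geq r_-/\eta\}.\label{eq:outer}
\end{equation}
The tip lies below the tangent in $Q_{r_+}$, so $\alpha\geq\omega_-:=\omega-C\eta$ in $Q_{r_+}$. Since $\overline\Omega$ contains the convex hull of $\Gamma_{r_+}$ and the tip,
\begin{equation}
\{0<r<r_+,\ 0<\alpha<\omega_-\}\subset\Omega.\label{eq:inner}
\end{equation}

\emph{Step 5: upper bound for $T$.} Take $G:=\min\{1,|N|/N_0(U)\}$. In the integral in \eqref{eq:energy} only the set $0<N<N_0(U)$ contributes, and there $G_N=1/N_0$ and $|G_U|\leq C\eta/N_0$. Hence
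$$\mathcal E(G\circ v;\Omega_\eta)\leq(1+C\eta)\mu\Lambda.$$
Let $r$ be good with $r_-/\eta\leq r\leq\delta^2$. In the initial point of $\Gamma_r$ we have $G\circ v=0$. In $Q_r$ we have $N\geq N_\Pi(U)-C\delta^2$ by \eqref{eq:near-polar}, so $G\circ v\geq1-C\eta$ by \eqref{eq:N0}. By \eqref{eq:outer} and the Cauchy--Schwarz inequality,
$$\int_{\Gamma_r}(G\circ v)_\alpha^2\,d\alpha\geq\frac{1-C\eta}\omega.$$
We integrate over these $r$ with respect to $dr/r$ and use \eqref{eq:bad}. The result is
\begin{equation}
T-2\log\frac1\delta-C_\eta\leq(1+C\eta)\mu\omega\Lambda.\label{eq:upper}
\end{equation}
If $r_-/\eta>\delta^2$, then \eqref{eq:upper} holds trivially.

\emph{Step 6: lower bound for $T$.} The set $\overline\Omega$ contains the triangle with vertices $P_2$, $0$ and $d\,\tau(\theta)$. Hence $r\geq r_d:=\mu d\sin\frac\theta2$ on $S$. Choose a cutoff $\zeta(r)$ with values in $[0,1]$ and $|\zeta'|\leq C/r$ which equals $1$ on $[r_d,r_+/2]$ and vanishes outside $(r_d/2,r_+)$. Put
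$$F:=\zeta(r)\min\{1,\alpha/\omega_-\}.$$
Then $\mathcal E(F;\Omega)\leq T/\omega_-+C$. The function $F$ vanishes on the wedge, near $\Sigma$ and near the tip. By \eqref{eq:inner} it equals $1$ on $S\cap\{r\leq r_+/2\}$.

Now let $G=G(U)$ be the continuous function which vanishes for $U\leq q_*-\delta^{1/4}$, has $G'=1/N_0$ for $|U-q_*|<\delta^{1/4}$, and is constant for larger $U$. That constant is $\Lambda'=\Lambda-O(\delta^{-1/4})$. Let $X\subset\overline\Omega$ be the set where $|U-q_*|\leq\delta^{1/4}$. By Lemma \ref{lem:area} and \eqref{eq:neck}, $v=v_*+O(\delta^{1/4})$ on $X$.

In particular $X$ misses the axis, where $v$ is horizontal. As $U=0$ in the tip, $G\circ v$ vanishes near the closed axis segment. In $P_1$ we have $U\geq M\cos\theta$ because $\beta_2\leq\theta$, and $M\cos\theta_s>q_*$ because $\beta_*>\theta_s$. So $G\circ v=\Lambda'$ in $P_1$. Finally $F=1$ on $X\cap S$ by \eqref{eq:localize}. Both $F$ and $G\circ v$ are Lipschitz on $\overline\Omega\cap\operatorname{supp}F$, and Stokes' theorem gives
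$$\Lambda'=\Big|\int_{\partial\Omega}F\,d(G\circ v)\Big|=\Big|\int_\Omega dF\wedge d(G\circ v)\Big|.$$
The last integrand vanishes almost everywhere outside $\Omega_\eta$. By \eqref{eq:energy}, \eqref{eq:neck} and \eqref{eq:N0}, we have $\mathcal E(G\circ v;\Omega_\eta)\leq(1+C\eta)\Lambda'/\mu$. The Cauchy--Schwarz inequality now yields
\begin{equation}
(\Lambda')^2\leq\Big(\frac T{\omega_-}+C\Big)(1+C\eta)\frac{\Lambda'}\mu.\label{eq:lower}
\end{equation}

By \eqref{eq:upper} and \eqref{eq:lower}, the upper and lower limits of $T/\Lambda$ as $\delta\downarrow0$ are both $\mu\omega+O(\eta)$. Since $\eta$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
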